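\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\dd}{\,\mathrm{d}}

\title{Online Edge Coloring with Unknown Maximum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online edge coloring of $n$-vertex graphs whose maximum degree $\Delta$ is not announced in advance. The greedy algorithm uses at most $2\Delta-1$ colors, and we ask how much better one can do when $\Delta$ is large compared with $\log n$.

For vertex arrivals, we show that the optimal competitive ratio is exactly $1+1/\sqrt2\approx1.707$. For every constant $\epsilon>0$, we give a deterministic algorithm that needs no information about the graph and uses $(1+1/\sqrt2+\epsilon)\Delta+O(\log n)$ colors. We also prove that no randomized algorithm has a smaller ratio, even on bipartite graphs. This closes the gap between $1.606$ and $1.777$ left by Cohen, Peng and Wajc (FOCS 2019) and by Blikstad, Svensson, Vintan and Wajc (STOC 2024).

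We then turn to edge arrivals, where to our knowledge nothing better than greedy was known. We give a deterministic algorithm that uses $1.99\Delta+O(\log n)$ colors. Both algorithms maintain a universal residual, an idea that Li, Lin, Miao and Wu introduced for allocating chores to online agents.
\end{abstract}

\section{Introduction}

An edge coloring of a graph gives different colors to edges that share an endpoint. A simple graph of maximum degree $\Delta$ needs $\Delta$ colors, and $\Delta+1$ colors suffice by Vizing's theorem~\cite{Viz64}. In the online problem, the graph is revealed gradually and every edge must be colored when it appears. The greedy algorithm uses at most $2\Delta-1$ colors. Bar-Noy, Motwani and Naor~\cite{BMN92} showed that no deterministic algorithm does better on certain $n$-vertex graphs with $\Delta=O(\log n)$. Later research has therefore concentrated on larger degrees.

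Most of this research assumes that the algorithm is told $\Delta$. Under that assumption, Blikstad, Svensson, Vintan and Wajc showed that $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$, first with a randomized algorithm~\cite{BSVW24a} and then with a deterministic one~\cite{BSVW25b}. However, $\Delta$ is the value of the offline optimum up to an additive one, so these algorithms rely on strong advice.

Cohen, Peng and Wajc~\cite{CPW19} studied the problem without this advice. They proved that the optimal ratio is $e/(e-1)$ for bipartite graphs in which the vertices of only one side arrive online. For general vertex arrivals, they proved a lower bound of $1.606$ and gave a fractional algorithm with ratio $1.777$. This algorithm was later rounded in~\cite{BSVW24a}. For edge arrivals, the best upper bound we are aware of is the ratio $2$ of greedy.

The following example illustrates the setting.

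\begin{tcolorbox}[colback=gray!15,colframe=gray!15]
\textbf{Booking Transfers.} Requests for data transfers between pairs of servers come in one at a time. Each request must be given a time slot at once, and a server can take part in one transfer per slot. The operator does not know how busy the busiest server will be. Whenever the requests stop, the number of slots should be close to the minimum possible.
\end{tcolorbox}

\paragraph{Edge Coloring with Unknown Degree.}
A simple graph is revealed in one of two ways. Under \emph{vertex arrivals}, each vertex appears together with its edges to earlier vertices. Under \emph{edge arrivals}, the edges appear one by one in an arbitrary order. The input may end at any time, so the number of colors must be within a factor of the \emph{current} maximum degree at all times.

\paragraph{Hardness of the Problem.}
Suppose that the maximum degree rises from $D-1$ to $D$ because new vertices of degree $D$ are attached to a set of old vertices. An algorithm with ratio $\alpha$ gains about $\alpha$ colors, but a new vertex needs $D$ different ones. The old vertices must therefore keep spending old colors, and they would like to spend those that they have used least. This concentrates the new vertices on a narrow set of colors, and the adversary can next treat these vertices as the old ones. Hence the algorithm has to protect the future of both endpoints of every edge. We address two questions.

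\begin{quote}
\emph{What is the optimal competitive ratio under vertex arrivals when the maximum degree is unknown?}
\end{quote}
\begin{quote}
\emph{Can greedy be beaten under edge arrivals when the maximum degree is unknown?}
\end{quote}

We settle both of them.

\subsection{Our Contributions}

We start with vertex arrivals. Throughout the paper, let $\alpha^*:=1+1/\sqrt2$.

\begin{tcolorbox}[colback=gray!15,colframe=gray!15]
{\bf Result 1} (Theorems~\ref{thm:vertex-upper} and~\ref{thm:vertex-lower}){\bf .}
{\em Under vertex arrivals, for every constant $\epsilon>0$, a deterministic algorithm with no information about the graph uses at most $(\alpha^*+\epsilon)\Delta+O(\log n)$ colors. No randomized algorithm has a competitive ratio below $\alpha^*$, even if it knows $n$ and the graph is bipartite with $\Delta=\Omega(n)$.}
\end{tcolorbox}

This improves both the upper bound $1.777$ and the lower bound $1.606$. The previous algorithm was randomized, and the two theorems show that randomization does not affect the ratio.

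\medskip

Edge arrivals are harder, because both endpoints of an edge may be old and may want to save complementary sets of colors. We show that greedy is suboptimal nevertheless.

\begin{tcolorbox}[colback=gray!15,colframe=gray!15]
{\bf Result 2} (Theorem~\ref{thm:edge-upper}){\bf .}
{\em Under edge arrivals, a deterministic algorithm with no information about the graph uses at most $1.99\Delta+O(\log n)$ colors.}
\end{tcolorbox}

By~\cite{BMN92}, a deterministic algorithm with ratio below $2$ cannot avoid the additive $\log n$ term. The lower bound of Result~1 also applies to edge arrivals, so their optimal ratio lies between $\alpha^*$ and $1.99$. We do not determine its exact value.

Both algorithms are first designed for a fractional version of the problem. They are then rounded by one deterministic procedure (Theorem~\ref{thm:rounding}), which calls the known-degree algorithm of~\cite{BSVW25b}. We make no claims about running time.

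\subsection{Technical Overview}

\paragraph{Universal residuals.}
Li, Lin, Miao and Wu~\cite{LLMW26} allocate chores to agents who arrive online. In their algorithm for binary costs, a bundle only has to be acceptable to its recipient, but the leftover chores must remain acceptable to every type of agent that could still come. They call this a \emph{universal residual}.

We apply this principle to the unused color capacity of each vertex, where the unknown is the future growth of the degree. Under vertex arrivals, we require that any $k$ colors carry a load of at most $d\cdot S(k/d)$ at a vertex of degree $d$, for a fixed concave function $S$. A new feature is that the recipient of the colors has a future as well, so the invariant must reproduce itself. The arriving vertex can accept any distribution that is no more concentrated than $S$. The old endpoint chooses the most concentrated such distribution, aims it at its least loaded colors, and must again end up below $S$. This fixed-point condition has a piecewise quadratic solution when the ratio is $\alpha^*$.

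\paragraph{Nested instances.}
For the lower bound, we associate with an arbitrary algorithm a function $Z$ that records the worst concentration of load it can be forced to create. We attach new vertices to a set that attains $Z$, and observe that they are bounded by $Z$ too. This gives an integral inequality for $Z$, and an explicit multiplier shows that it has no solution below $\alpha^*$.

\paragraph{Young colors.}
Under edge arrivals, each endpoint withholds its most loaded colors and offers the rest. This alone does not beat the ratio $2$. The two offers can be too small only when both degrees are close to the maximum. In that case we send the shortfall to the colors that entered the palette most recently, on which every vertex keeps a small reserve.

\paragraph{Rounding.}
We split the colors into blocks of geometrically growing size and assign each edge to a block by derandomizing an exponential potential~\cite{Rag88}. Each block is then an instance with a known degree bound. As in~\cite{LLMW26}, a summable sequence of weights removes the need to know the parameters in advance.

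\subsection{Related Work}

\paragraph{Known Maximum Degree.}
Greedy was first beaten for random-order arrivals~\cite{AMSZ03,BMM12,BGW21}, then for vertex arrivals~\cite{CPW19,SW21}, and then for adversarial edge arrivals~\cite{KLSST22,BSVW24a}. Deterministic algorithms appear in~\cite{DGS25,BSVW25a,BSVW25b}. Splitting a graph into subgraphs of smaller degree with separate palettes is a standard device; see, e.g.,~\cite{KS87}.

\paragraph{Unknown Maximum Degree.}
The closest work is~\cite{CPW19}. We take from it the use of a fractional relaxation, the idea of capping how much of an edge may go to one color, and the hard instance in which new vertices are attached to a fixed set while the degree grows. Their bounded water-filling algorithm uses one uniform cap. Our algorithm for vertex arrivals bounds the mass on every set of colors instead, and our lower bound applies their instance recursively.

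\paragraph{Online Matching and Load Balancing.}
For online matching under edge arrivals, greedy is optimal~\cite{GKMSW19}, in contrast to Result~2. The number $1/\alpha^*=2-\sqrt2$ is also the ratio of water-filling for fully online matching~\cite{HPTTWZ19}, although we know no reduction between the two problems. Majorization has been used in online load balancing~\cite{GMP05}. The concave majorant in Algorithm~\ref{alg:vertex} is the familiar ironing operation~\cite{Mye81}.

\section{Preliminaries}

All graphs are simple and have at least one edge. We write $[q]=\{1,\ldots,q\}$ and $z_+=\max\{z,0\}$, and $\log$ is the natural logarithm. An \emph{instance} is a graph together with an arrival order. Randomized algorithms face an oblivious adversary.

\begin{definition}[Competitive Ratio]
An online algorithm is \emph{$\alpha$-competitive} if it uses at most $\alpha\Delta+O(\log n)$ colors in expectation on every instance with $n$ vertices and maximum degree $\Delta$.
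\end{definition}

In the fractional problem, the colors are the points of $[0,\infty)$. A \emph{step function} is a finite linear combination of indicators of bounded intervals $[a,b)$. We write $|A|$ for the Lebesgue measure of a set $A$ of colors.

\begin{definition}[Fractional Coloring]
A \emph{fractional coloring} gives each edge $e$ a step function $x_e\ge0$ with $\int x_e=1$, such that the \emph{load} $\ell_v:=\sum_{e\ni v}x_e$ of every vertex $v$ is at most $1$ everywhere. Its \emph{span} is the least $B$ such that every $x_e$ vanishes outside $[0,B)$. An online fractional algorithm fixes $x_e$ when $e$ arrives.
\end{definition}

Apart from the greedy bound, the only outside result that we use is the following.

\begin{theorem}[{\cite[Theorem 3.1]{BSVW25b}}]\label{thm:known}
There is a constant $C_0$ such that, given $N$ and $k$, a deterministic online algorithm for edge arrivals colors every graph on the vertex set $[N]$ with maximum degree at most $k$ using at most $k+C_0\,k^{15/16}\log^{1/16}N$ colors.
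\end{theorem}

The theorem is stated in~\cite{BSVW25b} for a known maximum degree. An upper bound $k$ is enough: we may assume $k<N$, and the input can then be continued until its maximum degree is exactly $k$.

\section{From Fractional to Integral Colorings}

In this section, we reduce both arrival models to the fractional problem.

\begin{theorem}\label{thm:rounding}
Fix $\epsilon\in(0,1)$. There is a deterministic online procedure that receives the pairs $(e,x_e)$ of a fractional coloring one at a time, has no other information, and outputs an edge coloring. If the graph has $n$ vertices and the span is $B$, it uses at most $(1+\epsilon)^4B+O(\log n)$ colors.
\end{theorem}

Number the vertices $1,2,\ldots$ in order of appearance. For $j\ge0$, let
\[
b_j:=(1+\epsilon)^j,\qquad s_j:=\frac{b_j-1}{\epsilon},\qquad I_j:=[s_j,s_{j+1}),\qquad J_j:=[0,s_{j+1}).
\]
The \emph{block} $I_j$ has length $b_j$. We also define the weights
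\[
\omega_{v,j}:=\frac{1}{2v(v+1)(j+1)(j+2)},\qquad\text{so that}\qquad\sum_{v\ge1}\sum_{j\ge0}\omega_{v,j}=\frac12.
\]
We will assign each edge to a block. For $T\in\{I_j,J_j\}$, let $X_{v,T}$ be the number of edges at $v$ that have been assigned to blocks contained in $T$.

\begin{lemma}\label{lem:blocks}
The edges can be assigned online and deterministically to blocks that meet $[0,B)$ so that, for all $v$, $j$ and $T\in\{I_j,J_j\}$,
\[
X_{v,T}\le(1+\epsilon)\left(|T|+\frac{\log(1/\omega_{v,j})}{\epsilon}\right).
\]
\end{lemma}
\begin{proof}
Consider the potential
\[
\Phi:=\sum_{v\ge1}\sum_{j\ge0}\ \sum_{T\in\{I_j,J_j\}}\omega_{v,j}\,(1+\epsilon)^{X_{v,T}}\exp\left(-\epsilon\int_T\ell_v\right),
\]
which is initially $1$. Suppose that an arriving edge $e$ is assigned to $I_j$ with probability $\int_{I_j}x_e$. A term with $v\notin e$ does not change. A term with $v\in e$ is multiplied in expectation by $(1+\epsilon p)\exp(-\epsilon p)\le1$, where $p=\int_Tx_e$. Hence some block of positive probability does not increase $\Phi$, and we choose it. Only finitely many terms depend on this choice.

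It follows that every term of $\Phi$ is always at most $1$. The bound now follows from $\int_T\ell_v\le|T|$ and $\log(1+\epsilon)\ge\epsilon/(1+\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Fix a constant $\gamma\in(0,\epsilon^2]$ with $4C_0\gamma^{1/16}\le\epsilon$. Call a vertex $v$ \emph{admissible} for $I_j$ if $\log(1/\omega_{v,j})\le\gamma b_j$. The admissible vertices form a set $[N_j]$ with $N_j\le\exp(\gamma b_j)$.

If an edge is assigned to $I_j$ and both endpoints are admissible, we pass it to a copy of the algorithm of Theorem~\ref{thm:known}. This copy has its own palette and the parameters $N_j$ and $k_j:=\lfloor(1+\epsilon)^2b_j\rfloor$. The degree bound $k_j$ is valid by Lemma~\ref{lem:blocks}, since $\gamma\le\epsilon^2$. As $k_j\le4b_j$, the copy uses at most
\[
(1+\epsilon)^2b_j+4C_0\gamma^{1/16}b_j\le(1+\epsilon)^3b_j
\]
colors. Since $s_{j+1}=(1+\epsilon)s_j+1$, the blocks that meet $[0,B)$ have total length at most $(1+\epsilon)B+1$. Thus all copies together use $(1+\epsilon)^4B+O(1)$ colors.

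All other edges are colored greedily from one more palette. Let $j^*$ be the largest index for which vertex $n$ is not admissible. Then
\[
\gamma(1+\epsilon)^{j^*}<\log(1/\omega_{n,j^*})=O\bigl(\log n+\log(j^*+2)\bigr),
\]
so both $b_{j^*}$ and $\log(1/\omega_{n,j^*})$ are $O(\log n)$. Every greedily colored edge was assigned to a block inside $J_{j^*}$. By Lemma~\ref{lem:blocks}, these edges form a graph of maximum degree $O(\log n)$, and so greedy uses $O(\log n)$ colors.
\end{proof}

\section{Vertex Arrivals}

In this section, we prove that the optimal ratio under vertex arrivals is $\alpha^*$.

\subsection{The Algorithm and the Invariant}

Here all functions are constant on the unit intervals $[c-1,c)$. We call these intervals colors and treat the functions as vectors. Let $\beta:=\alpha^*-\frac12$, and note that
\begin{equation}\label{eq:beta}
\beta^2=\beta+\tfrac14\qquad\text{and}\qquad(\alpha^*)^2=2\beta+\tfrac12.
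\end{equation}
Define $S(y):=0$ for $y<0$, and
\[
S(y):=\begin{cases}
y,&0\le y\le\frac12,\\[2pt]
1-\dfrac{(\alpha^*-y)^2-\frac14}{2\beta},&\frac12\le y\le\beta,\\[6pt]
1,&y\ge\beta.
\end{cases}
\]
By~\eqref{eq:beta}, the pieces agree at $\frac12$ and at $\beta$. On the middle piece, the slope $(\alpha^*-y)/\beta$ decreases from $1$ to $1/(2\beta)$. Hence $S$ is nondecreasing, it is concave on $[0,\infty)$, and $S(y)\le\min\{1,y\}$ there. Let $U(k,d):=d\cdot S(k/d)$ for $d>0$, and let $U(k,0):=0$.

\begin{invariant}[Universal Residual]\label{inv:vertex}
For every vertex $v$ of current degree $d$ and every integer $k\ge0$, any $k$ colors have total load at most $U(k,d)$ at $v$. Equivalently, they have free capacity at least $k-U(k,d)$.
\end{invariant}

Since $U(1,d)\le1$, the invariant implies that no color is overloaded. Algorithm~\ref{alg:vertex} maintains it as follows. The function $Q$ describes the most concentrated distribution that the new vertex can accept, placed on the least loaded colors of the old endpoint. Adding this distribution may change the order of the loads, and the concave majorant corrects for that.

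\begin{algorithm}[!htb]
\caption{Fractional coloring under vertex arrivals}\label{alg:vertex}
\For{each arriving vertex $u$ with at least one edge}{
Let $D$ be the current maximum degree, counting the edges of $u$, and let $K\gets\lceil\alpha^*D\rceil$\;
Let $Q(k)\gets1-S\bigl((K-k)/D\bigr)$ for $k=0,\ldots,K$\;
\For{each edge $e=uv$}{
Order the first $K$ colors as $c_1,\ldots,c_K$ so that $\ell_v(c_1)\ge\cdots\ge\ell_v(c_K)$\;
Let $M(k)\gets\sum_{i\le k}\ell_v(c_i)$ for $k=0,\ldots,K$\;
Let $F$ be the least concave majorant of $M+Q$ on $\{0,\ldots,K\}$, and let $X\gets F-M$\;
Set $x_e(c_k)\gets X(k)-X(k-1)$ for $k\in[K]$\;
}
}
\end{algorithm}

\begin{theorem}\label{thm:vertex-upper}
Algorithm~\ref{alg:vertex} computes a fractional coloring of span at most $\lceil\alpha^*\Delta\rceil$. Consequently, for every $\epsilon>0$ there is a deterministic $(\alpha^*+\epsilon)$-competitive algorithm for vertex arrivals that knows neither $n$ nor $\Delta$.
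\end{theorem}

We first establish the property for which $S$ was chosen.

\begin{lemma}\label{lem:growth}
For all $k\ge0$ and $0\le d\le D-1$, we have $U(k,d+1)-U(k,d)\ge1-S(\alpha^*-k/D)$.
\end{lemma}
\begin{proof}
Let $G(y):=1-S(\alpha^*-y)$, which is nondecreasing. We claim that $S(y)-yS'(y)\ge G(y)$ for all $y\ge0$ other than $\beta$. For $y\le\frac12$, both sides are $0$. For $y>\beta$, the left side is $1$. For $\frac12\le y<\beta$, the point $\alpha^*-y$ also lies in the middle piece, and~\eqref{eq:beta} gives
\[
S(y)-yS'(y)=1-\frac{(\alpha^*)^2-y^2-\frac14}{2\beta}=\frac{y^2-\frac14}{2\beta}=G(y).
\]
The derivative of $U(k,s)$ with respect to $s$ is $S(y)-yS'(y)$ at $y=k/s$. For $0<s\le D$, it is therefore at least $G(k/s)\ge G(k/D)$. Integrating over $[d,d+1]$ proves the lemma.
\end{proof}

The next lemma shows that each edge is acceptable to the arriving vertex.

\begin{lemma}\label{lem:spread}
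The vector $x_e$ is nonnegative and sums to $1$. Any $k$ of its entries sum to at most $S(k/D)$.
\end{lemma}
\begin{proof}
The function $M$ is concave. The function $Q$ is convex and nonnegative, with $Q(0)=0$ and $Q(K)=1$. The least concave majorant $F$ equals $M+Q$ at $0$ and at $K$. Hence $X\ge Q$, $X(0)=0$ and $X(K)=1$.

We show that $X$ is convex. Fix $0<k<K$. If $X(k)=Q(k)$, then $X\ge Q$ implies that the second difference of $X$ at $k$ is at least that of $Q$, which is nonnegative. Otherwise $F(k)>M(k)+Q(k)$, so the second difference of $F$ at $k$ is zero. That of $X=F-M$ is then nonnegative, because $M$ is concave.

Therefore $0\le X(1)=x_e(c_1)\le\cdots\le x_e(c_K)$, and the entries sum to $1$. For $k\le K$, the $k$ largest entries sum to $1-X(K-k)\le1-Q(K-k)=S(k/D)$. For $k>K$, we have $S(k/D)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex-upper}]
We show that Invariant~\ref{inv:vertex} survives the arrival of $u$.

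Suppose that $u$ has degree $d$, where $1\le d\le D$. By Lemma~\ref{lem:spread}, any $k$ colors have load at most $d\cdot S(k/D)\le U(k,d)$ at $u$.

Now let $v$ be a neighbor of $u$, and let $d\le D-1$ be its degree before the arrival. Its load lies on the first $K$ colors, since $K$ never decreases. As $K\ge\alpha^*D$, the invariant and Lemma~\ref{lem:growth} give
\[
M(k)+Q(k)\le U(k,d)+1-S(\alpha^*-k/D)\le U(k,d+1)\qquad\text{for }0\le k\le K.
\]
The right side is concave in $k$, so $F(k)\le U(k,d+1)$ as well. The new load of $c_k$ at $v$ is $F(k)-F(k-1)$, which is nonincreasing in $k$. Hence the $k$ largest new loads sum to $F(k)$, and the invariant holds for $k\le K$. For $k>K$, it holds because $U(k,d+1)=d+1$.

Thus the output is a fractional coloring of span at most $\lceil\alpha^*\Delta\rceil$. The second statement follows from Theorem~\ref{thm:rounding}.
\end{proof}

\subsection{Lower Bound on the Competitive Ratio}

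We now show that the ratio $\alpha^*$ cannot be improved.

\begin{theorem}\label{thm:vertex-lower}
Fix $\epsilon>0$ and a randomized online algorithm for vertex arrivals, which may know $n$. There is a constant $C$ such that, for infinitely many $n$, some bipartite instance with $n$ vertices and $\Delta\ge n/C$ forces the algorithm to use at least $(\alpha^*-\epsilon)\Delta$ colors in expectation.
\end{theorem}

The first step removes the randomness.

\begin{lemma}\label{lem:to-fractional}
For every randomized online algorithm, there is a deterministic online fractional algorithm whose span is always at most the expected number of colors used so far.
\end{lemma}
\begin{proof}
Name the colors in order of first use. Then a given input has finitely many possible colorings, which we call histories. We maintain a partition of $[0,B)$, where $B$ is the expected number of colors. It has one interval of length $\Pr[H]$ for each pair $(H,c)$ such that history $H$ uses color $c$.

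When new edges arrive, each history splits into its continuations. We subdivide its intervals in proportion to their probabilities, and append an interval for each color that is new in a continuation. Let $x_e$ be the indicator of the union of the intervals $(H,c)$ in which $e$ has color $c$. Then $\int x_e=1$, and later subdivisions do not change $x_e$. Adjacent edges have disjoint supports, because every history is a proper coloring.
\end{proof}

Suppose that Theorem~\ref{thm:vertex-lower} fails, and let $\alpha:=\alpha^*-\epsilon$. We may assume that $\alpha\ge1$. Any instance can be padded to $n$ vertices by isolated vertices at the end. So Lemma~\ref{lem:to-fractional} gives, for each $n$, a fractional algorithm, and these algorithms satisfy the following.

\begin{quote}
$(\ast)$ For every $C$ and all sufficiently large $n$, the span is at most $\alpha\Delta$ on every bipartite instance with at most $n$ vertices and $\Delta\ge n/C$.
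\end{quote}

\paragraph{The Worst Concentration of Load.}
For given $n$ and an integer $R\ge1$, an \emph{$R$-sample} consists of a bipartite instance with at most $n/R$ vertices and maximum degree $d$, together with a set $P$ of at least $Rd$ vertices of degree $d$ on one side. Let $\ell_P$ be the average load of the vertices in $P$ at the end of this instance. Then $0\le\ell_P\le1$ and $\int\ell_P=d$. For $y\ge0$, the \emph{concentration} of the sample at $y$ is
\[
\frac1d\cdot\max_{|A|=yd}\int_A\ell_P.
\]
It lies in $[0,1]$, and it is nondecreasing and $1$-Lipschitz in $y$.

If $C\ge3R^2$ and $n$ is large, then $R$ disjoint complete bipartite graphs with $d=\lfloor n/(2R^2)\rfloor$ vertices per side give an $R$-sample with $d\ge n/C$. For such $C$, let $Z_{R,C}(y)$ be the limit superior, as $n\to\infty$, of the largest concentration at $y$ of an $R$-sample with $d\ge n/C$. This quantity is nondecreasing in $C$ and nonincreasing in $R$, so we can define
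\[
Z(y):=\lim_{R\to\infty}\ \lim_{C\to\infty}Z_{R,C}(y).
\]
The function $Z$ takes values in $[0,1]$ and is $1$-Lipschitz.

\begin{lemma}\label{lem:integral}
For every $y\in(0,\alpha]$, we have
\[
Z(y)+y\int_0^y\frac{1-Z(\alpha-z)}{z^2}\dd z\le y.
\]
\end{lemma}
\begin{proof}
Fix $\eta>0$ and integers $k,T\ge2$. For $1\le j\le k(T-1)$, let $y_j:=\alpha-y/(1+j/k)\ge0$. Choose $R_0$ such that $Z_{R_0,C}(y_j)\le Z(y_j)+\eta$ for all $j$ and $C$. Let $R:=2kT^2R_0$, and choose $C\ge3R^2$ such that $Z_{R,C}(y)>Z(y)-\eta$.

For infinitely many $n$, there are an $R$-sample with $d\ge n/C$ and a set $A$ of colors with
\[
|A|=yd\qquad\text{and}\qquad\int_A\ell_P\ge(Z(y)-\eta)d.
\]
From now on, $n$ is a large value of this kind. By $(\ast)$, we may take $A\subseteq[0,\alpha d]$. Let $N\ge Rd$ be the number of vertices in $P$.

We continue the instance in phases $j=1,\ldots,k(T-1)$. Let $\delta:=\lfloor d/k\rfloor$ and $D_j:=d+j\delta\le Td\le N$. In phase $j$, a set $P_j$ of $\lfloor N\delta/D_j\rfloor$ new vertices arrives. Each is joined to the next $D_j$ vertices of $P$ in a fixed cyclic order. Every vertex of $P$ gains at most $\delta$ edges in the phase, so the graph stays simple and bipartite, and its maximum degree becomes $D_j$.

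The set $P_j$ has at least $R\delta/T-1\ge R_0D_j$ vertices, and the whole instance has at most $Tn/R\le n/R_0$ vertices. Hence the instance up to the end of phase $j$, together with $P_j$, is an $R_0$-sample. As $n$ is large, its concentration at $y_j$ is at most $Z(y_j)+2\eta$.

By $(\ast)$, the load $\ell_{P_j}$ is supported in $[0,\alpha D_j]$. The part of this interval outside $A$ has measure $\alpha D_j-yd\le y_jD_j$. Therefore the edges of phase $j$ place, on average, a mass of at least $1-Z(y_j)-2\eta$ on $A$. There are between $N(\delta-1)$ and $N\delta$ such edges, and each has one endpoint in $P$. So phase $j$ increases $\int_A\ell_P$ by at least
\[
(\delta-1)\bigl(1-Z(y_j)\bigr)-2\eta\delta.
\]
At the end, we still have $\int_A\ell_P\le|A|=yd$. Dividing by $d$ and letting $n\to\infty$, we obtain
\[
Z(y)-\eta+\frac1k\sum_{j=1}^{k(T-1)}\bigl(1-Z(y_j)\bigr)-2\eta T\le y.
\]
Now let $\eta\to0$, then $k\to\infty$, and then $T\to\infty$. This gives
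\[
Z(y)+\int_1^\infty\bigl(1-Z(\alpha-y/s)\bigr)\dd s\le y,
\]
and the substitution $z=y/s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex-lower}]
For $y\in(0,\alpha]$, let
\[
g(y):=y-y\int_0^y\frac{1-Z(\alpha-z)}{z^2}\dd z.
\]
By Lemma~\ref{lem:integral}, the integral is finite and $Z(y)\le g(y)\le y$. Since $Z$ is continuous, $g$ is continuously differentiable. For $0<y<\alpha$, we have
\begin{equation}\label{eq:ode}
y\,g'(y)=g(y)-1+Z(\alpha-y)\le g(y)+g(\alpha-y)-1.
\end{equation}
Let $b:=\alpha/\sqrt2$ and $a:=\alpha-b$, so that the map $y\mapsto\alpha-y$ preserves $[a,b]$. Define
\[
p(y):=\frac{\alpha^2-2y^2}{4y(\alpha-y)}=\frac12+\frac\alpha4\left(\frac1y-\frac1{\alpha-y}\right)\qquad\text{and}\qquad m(y):=\frac{p(y)}y.
\]
The first expression shows that $p\ge0$ on $[a,b]$ and $p(b)=0$. The second shows that $p(y)+p(\alpha-y)=1$, so $p(a)=1$. It also gives
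\[
m(y)+m(\alpha-y)=\frac\alpha4\left(\frac1{y^2}+\frac1{(\alpha-y)^2}\right)=-p'(y).
\]
In particular, $\int_a^bm=\frac12(p(a)-p(b))=\frac12$. We multiply~\eqref{eq:ode} by $m(y)\ge0$ and integrate over $[a,b]$:
\[
\int_a^bp\,g'\le\int_a^b\bigl(m(y)+m(\alpha-y)\bigr)g(y)\dd y-\frac12=-\int_a^bp'g-\frac12.
\]
Hence $-g(a)=p(b)g(b)-p(a)g(a)\le-\frac12$, and so
\[
\alpha\left(1-\frac1{\sqrt2}\right)=a\ge g(a)\ge\frac12.
\]
This means that $\alpha\ge1+1/\sqrt2$, which contradicts $\alpha=\alpha^*-\epsilon$.
\end{proof}

\section{Edge Arrivals}

In this section, both endpoints of an arriving edge may already carry load. We prove the following.

\begin{theorem}\label{thm:edge-upper}
Under edge arrivals, there is a deterministic algorithm that knows neither $n$ nor $\Delta$ and uses at most $1.99\Delta+O(\log n)$ colors.
\end{theorem}

\subsection{The Algorithm and the Invariant}

We use the constants
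\[
\alpha:=1.9898,\quad V:=0.8899,\quad W:=0.25,\quad w:=0.04,\quad\tau:=0.172,\quad\lambda:=1-\frac{\alpha-2V}W=0.16,
\]
and the function
\[
\phi(\theta):=\frac VW\Bigl(\exp\bigl(W(1-\theta)\bigr)-1\Bigr).
\]
It is convex, and it satisfies $\phi(1)=0$, $-\phi'=V+W\phi$ and $\phi(\theta)\ge V(1-\theta)$. The constants were chosen for the following inequalities, which are checked in Appendix~\ref{app:numbers}.

\begin{claim}\label{claim:numbers}
We have
\begin{enumerate}
\item[(a)] $\dfrac{\lambda^2W}{2Vw}+\dfrac{\lambda}{\alpha-w}+5\cdot10^{-6}\le\tau$;
\item[(b)] $\phi(\tau)-\tau\phi'(\tau)\ge1+\tau w$;
\item[(c)] $V(1-2\tau)\ge2w/W$.
\end{enumerate}
\end{claim}

The algorithm keeps a nondecreasing \emph{scale} $D$. Its palette is $[0,\alpha D)$, and the colors in $Y:=[(\alpha-w)D,\alpha D)$ are called \emph{young}. Each $x_e$ is the sum of a \emph{regular} part and an \emph{overflow} part, and overflow is placed only on young colors. Let $r_v$ and $f_v$ be the sums of the regular and overflow parts of the edges at $v$. The \emph{charged load} of $v$ is
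\[
L_v(c):=\begin{cases}
r_v(c)+\tau,&c\in Y,\\
r_v(c)+f_v(c),&c\notin Y.
\end{cases}
\]
In other words, a young color is charged in advance for all the overflow that it may receive.

\begin{algorithm}[!htb]
\caption{Fractional coloring under edge arrivals}\label{alg:edge}
Let $D\gets10^6$\;
\For{each arriving edge $e=uu'$}{
Let $d_u$ and $d_{u'}$ be the degrees of its endpoints, counting $e$\;
Update $D\gets\max\{D,d_u+1,d_{u'}+1\}$, and let $h\gets1/(WD)$\;
\For{$v\in\{u,u'\}$}{
Choose $\theta_v\ge0$ so that the \emph{offer} $o_v:=\min\{h,(\theta_v-L_v)_+\}$, defined on $[0,\alpha D)$, satisfies $\int o_v=h(\alpha D-Vd_v)$\;
}
Let $z\gets\min\{o_u,o_{u'}\}$ and $\mu\gets\int z$\;
Set $x_e\gets\dfrac{z}{\max\{1,\mu\}}+\dfrac{(1-\mu)_+}{wD}\cdot\mathbf 1_Y$\tcp*{regular part + overflow part}
}
\end{algorithm}

In Algorithm~\ref{alg:edge}, the level $\theta_v$ exists because $\int o_v$ grows continuously from $0$ to $h\alpha D$ as $\theta_v$ increases. Each $x_e$ is a nonnegative step function with integral $1$. It remains to bound the loads.

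As before, the invariant limits the concentration of load at a vertex. This time it is more convenient to index it by levels than by numbers of colors. Let
\[
E_v(\theta):=\int_0^{\alpha D}\bigl(L_v(c)-\theta\bigr)_+\dd c.
\]

\begin{invariant}[Universal Residual]\label{inv:edge}
For every vertex $v$ of current degree $d$ and every $\theta\in[\tau,1]$, we have $E_v(\theta)\le d\cdot\phi(\theta)$.
\end{invariant}

At $\theta=1$, the invariant says that $L_v\le1$. The next lemma shows that the advance charge is large enough, and hence that $\ell_v\le L_v$.

\begin{lemma}\label{lem:overflow}
At all times, $f_v(c)\le\tau$ for every vertex $v$ and color $c$.
\end{lemma}
\begin{proof}
Suppose that the $d$th edge at $v$ is $vv'$ and that it is processed at scale $D$. Both offers are at most $h$, so $z\ge o_v+o_{v'}-h$ on the palette. As the degree of $v'$ is at most $D$, we get $\mu\ge h(\alpha D-VD-Vd)$. That is,
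\begin{equation}\label{eq:overflow}
1-\mu\le\lambda-\frac VW\left(1-\frac dD\right).
\end{equation}
The color $c$ is young only when $D_0<D\le D_1$, where $D_0:=c/\alpha$ and $D_1:=c/(\alpha-w)$. If this ever happens, then $D_1\ge10^6$, and so $D_0\ge0.97\cdot10^6$. The right side of~\eqref{eq:overflow} decreases with $D$. Therefore the $d$th edge adds nothing to $f_v(c)$ if $d>D_1$, and otherwise adds at most
\[
\psi(d):=\frac1{wD'}\left(\lambda-\frac VW\left(1-\frac d{D'}\right)\right)_+,\qquad\text{where }D':=\max\{d,D_0\}.
\]
The function $\psi$ is nondecreasing up to $D_0$ and decreasing afterwards. Its maximum is $\lambda/(wD_0)<5\cdot10^{-6}$. Hence
\[
f_v(c)\le\int_0^{D_0}\psi+\int_{D_0}^{D_1}\psi+5\cdot10^{-6}
=\frac{\lambda^2W}{2Vw}+\frac\lambda w\log\frac\alpha{\alpha-w}+5\cdot10^{-6}.
\]
Since $\log\frac{\alpha}{\alpha-w}\le\frac{w}{\alpha-w}$, the lemma follows from Claim~\ref{claim:numbers}(a).
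\end{proof}

\subsection{Maintaining the Invariant}

The invariant holds for a vertex without edges, whose charged load is at most $\tau$. It is also preserved when $D$ increases. Indeed, the charged load of an existing color does not rise, by Lemma~\ref{lem:overflow}, and a new color has charged load at most $\tau$.

It remains to consider the coloring of an edge. Fix an endpoint $v$, and let $d$ be its degree \emph{before} the edge, so that $d_v=d+1$ and $d\le D-2$. Let $L$ and $E$ denote $L_v$ and $E_v$ after the scale has been updated and before the edge is colored. We first extend the invariant to levels below $\tau$.

\begin{lemma}\label{lem:low-levels}
For every $\theta\in[0,1]$, we have $E(\theta)\le d\,\phi(\theta)+w(D-d)(\tau-\theta)_+$.
\end{lemma}
\begin{proof}
For $\theta\ge\tau$, this is the invariant. Let $\theta<\tau$. The edges at $v$ have total mass $d$, and the young colors have measure $wD$. Thus
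\[
E(0)\le d+\tau wD=d(1+\tau w)+\tau w(D-d).
\]
The function $E$ is convex, and $E(\tau)\le d\,\phi(\tau)$. Using Claim~\ref{claim:numbers}(b) in the second step, we obtain
\begin{align*}
E(\theta)&\le d\,\phi(\tau)+\frac{\tau-\theta}{\tau}\Bigl(d\bigl(1+\tau w-\phi(\tau)\bigr)+\tau w(D-d)\Bigr)\\
&\le d\bigl(\phi(\tau)+(\theta-\tau)\phi'(\tau)\bigr)+w(D-d)(\tau-\theta).
\end{align*}
The convex function $\phi$ lies above its tangent at $\tau$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:step}
After the edge is colored, $E_v(\theta)\le(d+1)\phi(\theta)$ for every $\theta\in[\tau,1]$.
\end{lemma}
\begin{proof}
The overflow part does not change the charged load, and the regular part is at most $o_v$. So the new charged load is at most $L+o_v$.

Suppose first that $\theta\ge\theta_v$. Wherever $o_v>0$, we have $L+o_v\le\theta_v\le\theta$. Hence $E_v(\theta)$ does not increase.

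Now suppose that $\theta<\theta_v$. Wherever $o_v<h$, we have $L+o_v\ge\theta_v>\theta$. Thus, on the whole palette,
\[
(L+o_v-\theta)_+=(L+h-\theta)_+-(h-o_v).
\]
Integrating, and using $\int(h-o_v)=hV(d+1)$, gives
\begin{equation}\label{eq:step}
E_v(\theta)\le E(\theta-h)-\frac VW\cdot\frac{d+1}D.
\end{equation}
Note that $h\le\tau$, so Lemma~\ref{lem:low-levels} applies at $\theta-h$. Since $Wh=1/D$ and $\exp(1/D)-1\le1/(D-1)$, we have
\[
\phi(\theta-h)\le\phi(\theta)+\frac{\phi(\theta)+V/W}{D-1}.
\]
We substitute these bounds into~\eqref{eq:step} and use $\frac d{D-1}\le\frac{d+1}D$. This yields
\[
E_v(\theta)\le(d+1)\phi(\theta)-\frac{D-1-d}{D-1}\,\phi(\theta)+w(D-d)(\tau+h-\theta)_+.
\]
If $\theta\ge\tau+h$, the last term vanishes and we are done. Otherwise $\theta<2\tau$, and Claim~\ref{claim:numbers}(c) gives $\phi(\theta)\ge V(1-2\tau)\ge2w/W$. As $D-d\ge2$, it follows that
\[
\frac{D-1-d}{D-1}\,\phi(\theta)\ge\frac{D-d}{2D}\cdot\frac{2w}W=w(D-d)h\ge w(D-d)(\tau+h-\theta)_+.\qedhere
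\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge-upper}]
By Lemma~\ref{lem:step}, Invariant~\ref{inv:edge} holds at all times. Together with Lemma~\ref{lem:overflow}, it gives $\ell_v\le L_v\le1$ for every $v$. So Algorithm~\ref{alg:edge} computes a fractional coloring of span at most $\alpha(\Delta+10^6)$. We apply Theorem~\ref{thm:rounding} with $\epsilon=2\cdot10^{-5}$, for which $(1+\epsilon)^4\alpha<1.0001\cdot1.9898<1.99$.
\end{proof}

\section{Conclusion and Open Problems}

We studied online edge coloring without knowledge of the maximum degree. Under vertex arrivals, the optimal competitive ratio is $1+1/\sqrt2$, for deterministic and randomized algorithms alike. Under edge arrivals, the ratio is at most $1.99$, so greedy is not optimal once $\Delta$ exceeds a sufficiently large multiple of $\log n$.

The main remaining question is the exact ratio for edge arrivals. We do not expect $1.99$ to be tight, and we do not know whether edge arrivals are strictly harder than vertex arrivals. It would also be interesting to treat multigraphs, to which Theorem~\ref{thm:known} does not apply. Finally, randomization lowers the degree threshold to $\sqrt{\log n}$ when $\Delta$ is known~\cite{BSVW25b}. We leave open whether it does so when $\Delta$ is unknown.

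\section*{Declaration of AI Use}
The results, proofs and text of this paper were produced by an AI system.

\appendix

\section{Proof of Claim~\ref{claim:numbers}}\label{app:numbers}

For (a), we have
\[
\frac{\lambda^2W}{2Vw}=\frac{0.0064}{0.071192}<0.0899\qquad\text{and}\qquad\frac\lambda{\alpha-w}=\frac{0.16}{1.9498}<0.08207.
\]
The left side is therefore less than $0.171975<\tau$.

For (b), the identity $-\phi'=V+W\phi$ gives
\[
\phi(\tau)-\tau\phi'(\tau)=\frac VW\Bigl((1+\tau W)\exp\bigl(W(1-\tau)\bigr)-1\Bigr)=3.5596\,\bigl(1.043\exp(0.207)-1\bigr).
\]
The first five terms of the exponential series show that $\exp(0.207)>1.229979$. Hence the right side exceeds $3.5596\cdot0.282868>1.00689$, while $1+\tau w=1.00688$.

For (c), we have $V(1-2\tau)=0.8899\cdot0.656>0.58$ and $2w/W=0.32$. \qed

\end{document}
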